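\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Obs}[Thm]{Observation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{{\cal U}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\ran}{{\rm ran}\,}
\newcommand{\wlim}{\mathop{\mbox{\rm w-lim}}}

\begin{document}

\title{Spaces Without $\ell_p$ Determined by Their Uniform Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract:}
We construct a reflexive Banach space $Z$, containing no $\ell_p$ and no
infinite dimensional superreflexive subspace, such that every Banach space
uniformly homeomorphic or coarsely equivalent to $Z$ is isomorphic to $Z$.
There is a continuum of totally incomparable spaces of this kind. The proof
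rests on a linearization theorem for coarse retractions, which also shows that
the coarse retracts of Tsirelson's original space $T^*$ are exactly the spaces
isomorphic to its complemented subspaces.

\section{Introduction} \label{S:intro}

A Banach space $Z$ is {\em determined by its uniform structure} if every Banach
space uniformly homeomorphic to $Z$ is isomorphic to $Z$. Not every separable
space has this property \cite{R}, and few are known to have it. The known
examples are $\ell_2$ \cite{E}, the spaces $\ell_p$ for $1<p<\infty$
\cite{JLS}, certain finite direct sums of these \cite{JLS}, \cite{KR}, and
certain $\ell_p$-sums of finite dimensional spaces \cite{K}; see \cite{BaL} for
a recent account. Every example we know of is superreflexive and contains some
$\ell_p$. Are these two features necessary? The natural test cases point
towards yes. Johnson, Lindenstrauss and Schechtman \cite{JLS} showed that the
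$p$-convexified Tsirelson space $T^{(p)}$ is uniformly homeomorphic to
$T^{(p)}\oplus\ell_p$ for $1\leq p<\infty$, and that for $p>1$ its uniform class
consists of exactly these two spaces. Braga \cite{Br} extended this to coarse
equivalences and asked what can be said for $p=1$. Su\'arez de la Fuente
\cite{S} recently found a twisted version of $T^{(2)}$ whose uniform class has
three members, one of which is obtained by adding $\ell_2$.

\bigskip
\noindent
We show that neither feature is necessary (theorem~\ref{T:main}). The examples
lie at the $c_0$ end of the scale, where reflexivity is a coarse invariant by
the work of Baudier, Lancien, Motakis and Schlumprecht \cite{BLS}, \cite{BLMS}.
The ultrapowers of such spaces contain $c_0$, so the differentiation arguments
used in \cite{JLS} are not available. In section~\ref{S:retracts} we
differentiate only the reflexive component of a Lipschitz map and replace the
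other component by a linear embedding into $\ell_\infty$. The error committed
is a compact operator. In section~\ref{S:space} we start from a space of
Ferenczi and Rosendal \cite{FR} and take a maximum over geometrically weighted
translates, which makes the shift bounded. In the resulting space every
operator that is left invertible modulo the compact operators is Fredholm. This
takes the place of Pe{\l}czy\'nski's decomposition method. For $T^*$ itself we
identify the coarse retracts (corollary~\ref{C:tsirelson}), but we do not decide
whether $T^*$ is determined by its uniform structure.

\section{Preliminaries} \label{S:prel}

All spaces are real, and operators are bounded and linear. Direct sums carry the
sum norm. We use \cite{LT} for the linear theory and \cite{BL} for the nonlinear
theory. A space with a 1-unconditional basis $(e_i)$ is regarded as a lattice of
sequences, with $c_{00}$ the span of the basis. For $I\subseteq\N$ we write $Ix$
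for the restriction of $x$ to $I$, and we put $P_mx=[1,m]x$. The smallest
interval containing $\supp x$ is denoted by $\ran x$.

\begin{Def}
A map $f:X\to Y$ between Banach spaces is {\em coarse} if for some $L$
\begin{equation} \label{E:coarse}
\|f(x)-f(x')\|\leq L\|x-x'\|+L \quad\mbox{for all } x,x'\in X.
\end{equation}
$X$ is a {\em coarse retract} of $Y$ if there are coarse maps $f:X\to Y$ and
$g:Y\to X$ with $\sup_x\|g(f(x))-x\|<\infty$. If they can be chosen so that also
$\sup_y\|f(g(y))-y\|<\infty$, then $X$ and $Y$ are {\em coarsely equivalent}.
\end{Def}

\noindent
By subdividing segments one sees that (\ref{E:coarse}) holds as soon as
$\|f(x)-f(x')\|$ is bounded on the pairs with $\|x-x'\|\leq\delta$, for some
$\delta>0$. Hence uniformly homeomorphic spaces are coarsely equivalent. If $X$
is a coarse retract of $Y$, then $\|f(x)-f(x')\|$ is large whenever $\|x-x'\|$
is large, so $f$ is a coarse embedding.

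\begin{Def} \label{D:strong}
A 1-unconditional basis $(e_i)$ is {\em strongly asymptotic $c_0$} if there is
$C\geq1$ with the following property. For every $n$ there is $m$ such that
\[ \Big\|\sum_{k=1}^n z_k\Big\|\leq C\max_k\|z_k\| \]
whenever $z_1,\ldots,z_n\in c_{00}$ are disjointly supported in $(m,\infty)$.
\end{Def}

\noindent
Such bases are called strongly asymptotically $\ell_\infty$ in \cite{FR}. A
coordinatewise maximum of $n$ positive vectors is a sum of $n$ disjoint vectors,
each dominated by one of them. So, by density, the condition gives
\begin{equation} \label{E:sup}
\Big\|\bigvee_{k=1}^n|z_k|\Big\|\leq C\max_k\|z_k\|
\quad\mbox{for all } z_1,\ldots,z_n\in[e_i]_{i>m}.
\end{equation}
Since $n$ successive normalized blocks supported beyond $m$ are $C$-equivalent
to the unit vector basis of $\ell_\infty^n$, a space with such a basis is
asymptotic $c_0$ in the sense of \cite{BLMS}. We need the following two results.

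\begin{Thm}\cite[Theorem A]{BLMS} \label{T:blms}
A Banach space which coarsely embeds into a reflexive asymptotic $c_0$ space is
reflexive.
\end{Thm}

\begin{Thm}\cite{FR} \label{T:fr}
There is a Banach space $V$ with a normalized 1-unconditional basis which is
strongly asymptotic $c_0$ and {\em tight by support}. The latter means that two
disjointly supported block sequences never span isomorphic spaces.
\end{Thm}

\noindent
This is the space $X_u^*$ of \cite{FR}, whose predual is a space of the type
constructed in \cite{ADKM}. Both properties are invariant under renorming, so
there is no loss in taking the basis to be normalized and 1-unconditional.

\bigskip
\noindent
Fix a free ultrafilter $\U$ on $\N$. If $Y$ is reflexive, the map
$(y_j)\mapsto\wlim_\U y_j$ is a projection of the ultrapower $Y_\U$ onto $Y$. We
denote its kernel by $Y^0$, so that $Y_\U=Y\oplus Y^0$. If $A:X\to Y$ is an
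operator between reflexive spaces, its ultrapower $A_\U$ maps $X^0$ into $Y^0$.
If $A$ is compact, then $A_\U$ vanishes on $X^0$.

\begin{Obs} \label{O:fredholm}
Let $A:X\to Y$ and $B:Y\to X$ be operators such that $I_X-BA$ is compact. Then
$BA$ is Fredholm. Hence $A$ has finite dimensional kernel and closed range, and
$A$ maps some finite codimensional subspace of $X$ isomorphically onto a
complemented subspace of $Y$.
\end{Obs}

\section{Linearizing coarse retractions} \label{S:retracts}

The purpose of this section is to prove

\begin{Thm} \label{T:retract}
Let $Z$ be a reflexive space with a strongly asymptotic $c_0$ basis, and let the
Banach space $X$ be a coarse retract of $Z$.
\begin{itemize}
\item[(1)] $X$ is separable and reflexive, and there are operators $A:X\to Z$
 and $B:Z\to X$ such that $I_X-BA$ is compact.
\item[(2)] If in addition $Z$ is a coarse retract of $X$, then there are
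 operators $A':Z\to X$ and $B':X\to Z$ such that $I_Z-B'A'$ is compact.
\end{itemize}
\end{Thm}

\noindent
We begin with a statement about Lipschitz maps. Say that a Banach lattice $E$
has {\em bounded suprema} if there is $C\geq1$ such that
$\|\bigvee_1^n|u_k|\|\leq C\max_k\|u_k\|$ for all $n$ and all
$u_1,\ldots,u_n\in E$. The use of ultrapowers, derivatives and injectivity below
follows Heinrich and Mankiewicz \cite{HM}. The averaging in step 2 is
Lindenstrauss's linearization theorem \cite{L} (see \cite[Chapter 7]{BL}), and we
include its short proof.

\begin{Prop} \label{P:linear}
Let $X$ and $Y$ be reflexive, with $X$ separable, and let $E$ be a Banach
lattice with bounded suprema. Suppose that $F:X\to Y\oplus E$ and
$G:Y\oplus E\to X$ are Lipschitz maps with $G\circ F=I_X$. Then there are
operators $A:X\to Y$ and $B:Y\to X$ such that $I_X-BA$ is compact.
\end{Prop}

\noindent
{\bf Proof} Write $F=(F_1,F_2)$, and let $L\geq1$ be a Lipschitz constant for
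both $F$ and $G$. A Lipschitz map from a separable Banach space into a reflexive
space is G\^ateaux differentiable at some point \cite[Chapter 6]{BL}. Let $x_0$
be such a point for $F_1$. After replacing $F$ by $F(x_0+\cdot)-F(x_0)$ and $G$
by $G(F(x_0)+\cdot)-x_0$, we may assume that $F(0)=0$, that $G(0)=0$, and that
\[ Ax=\lim_{t\to0}t^{-1}F_1(tx) \]
defines an operator $A:X\to Y$. Fix a linear isometric embedding
$J:X\to\ell_\infty$.

\bigskip
\noindent
{\bf Step 1.} {\em There is a Lipschitz map $H:Y\oplus\ell_\infty\to X$ with
$H(Ax,Jx)=x$ for all $x\in X$.}

\bigskip
\noindent
We may assume $X\neq\{0\}$. Let $S\subset X$ be a finite set containing $0$ and
at least one other point, and let $t>0$. The map $\varphi(s)=t^{-1}F_2(ts)$ is
$L$-Lipschitz. Therefore the element
\[ u=\bigvee_{s,s'\in S,\ s\neq s'}\frac{|\varphi(s)-\varphi(s')|}{\|s-s'\|} \]
of $E$ has norm at most $CL$. Define $\Psi:\ell_\infty\to E$ by McShane's
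formula
\[ \Psi(\xi)=\bigwedge_{s\in S}\big(\varphi(s)+\|\xi-Js\|\,u\big). \]
For $s,s'\in S$ we have $\varphi(s')+\|s-s'\|u\geq\varphi(s)$, and so
$\Psi(Js)=\varphi(s)$. Also $|\Psi(\xi)-\Psi(\xi')|\leq\|\xi-\xi'\|u$, so $\Psi$
is $CL$-Lipschitz. Put
\[ H_{S,t}(y,\xi)=t^{-1}G(ty,t\Psi(\xi)). \]
This map is $CL^2$-Lipschitz and vanishes at $0$. For $s\in S$ we have
$s=t^{-1}G(F_1(ts),t\Psi(Js))$, whence
\begin{equation} \label{E:error}
\|H_{S,t}(As,Js)-s\|\leq L\|As-t^{-1}F_1(ts)\|.
\end{equation}
Direct the pairs $(S,t)$ by letting $S$ increase and $t$ decrease to $0$, and
take an ultrafilter containing the order filter. Since $X$ is reflexive, the maps
$H_{S,t}$ have a pointwise weak limit $H$ along this ultrafilter. The map $H$ is
$CL^2$-Lipschitz, and $H(Ax,Jx)=x$ for every $x$ by (\ref{E:error}).

\bigskip
\noindent
{\bf Step 2.} {\em There is an operator $\Lambda:Y\oplus\ell_\infty\to X$ with
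$\Lambda(Ax,Jx)=x$ for all $x\in X$.}

\bigskip
\noindent
Let $W=Y\oplus\ell_\infty$ and $W_0=\{(Ax,Jx):x\in X\}$. Note that $H$ is linear
on $W_0$. Every abelian group has an invariant mean. As $X$ is reflexive, such a
mean can be applied weakly to bounded $X$-valued functions on the group, and we
denote the result by ${\bf m}$. Define
\[ H_1(w)=\mathop{\bf m}_{v\in W_0}\big[H(w+v)-H(v)\big],\qquad
   \Lambda(w)=\mathop{\bf m}_{v\in W}\big[H_1(w+v)-H_1(v)\big]. \]
The map $H_1$ is $CL^2$-Lipschitz. By invariance and the linearity of $H$ on
$W_0$,
\[ H_1(w+v_0)=H_1(w)+H(v_0)\quad\mbox{for } w\in W,\ v_0\in W_0. \]
Hence $\Lambda=H$ on $W_0$. By invariance again $\Lambda$ is additive, and
$\|\Lambda(w)\|\leq CL^2\|w\|$. So $\Lambda$ is an operator.

\bigskip
\noindent
Now write $\Lambda(y,\xi)=By+R\xi$. Then $I_X-BA=RJ$. Both $J:X\to\ell_\infty$
and $R:\ell_\infty\to X$ are weakly compact, because $X$ is reflexive. Since
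$\ell_\infty$ has the Dunford--Pettis property, $RJ$ is compact. \hfill $\Box$

\begin{Lem} \label{L:tail}
If $Z$ is reflexive and has a strongly asymptotic $c_0$ basis, then $Z^0$ is a
Banach lattice with bounded suprema.
\end{Lem}

\noindent
{\bf Proof} A bounded sequence in $Z$ is weakly null along $\U$ if and only if
it is coordinatewise null along $\U$. Hence $Z^0$ is a closed sublattice of
$Z_\U$. Given $u_1,\ldots,u_n\in Z^0$, choose $m$ for $n$ as in
definition~\ref{D:strong}. Applying $I-P_m$ to a sequence representing $u_k$
does not change $u_k$. So all the $u_k$ are represented by sequences in
$[e_i]_{i>m}$, and we may apply (\ref{E:sup}) termwise. \hfill $\Box$

\bigskip
\noindent
{\bf Proof of theorem~\ref{T:retract}} We first make a general remark. Suppose
that $X_1$ and $Y_1$ are reflexive and that $f:X_1\to Y_1$ and $g:Y_1\to X_1$
exhibit $X_1$ as a coarse retract of $Y_1$. Put
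\begin{equation} \label{E:blowdown}
F(x)=\big(j^{-1}f(jx)\big)_j\in(Y_1)_\U,\qquad
G\big((y_j)_j\big)=\wlim_\U\, j^{-1}g(jy_j)\in X_1.
\end{equation}
By (\ref{E:coarse}) these are well defined Lipschitz maps between $X_1$ and
$(Y_1)_\U=Y_1\oplus Y_1^0$. Moreover
$G(F(x))=\wlim_\U j^{-1}g(f(jx))=x$.

\bigskip
\noindent
{\bf (1)} $X$ coarsely embeds into $Z$, so it is reflexive by
theorem~\ref{T:blms}. Under the coarse map from $Z$ to $X$, a countable dense
subset of $Z$ goes to a countable set $D$ from which every point of $X$ has
uniformly bounded distance. The rational multiples of $D$ are then dense, so $X$
is separable. Now use (\ref{E:blowdown}) with $X_1=X$ and $Y_1=Z$. By
lemma~\ref{L:tail}, proposition~\ref{P:linear} applies with $Y=Z$ and $E=Z^0$.

\bigskip
\noindent
{\bf (2)} By (\ref{E:blowdown}) with $X_1=Z$ and $Y_1=X$ there are Lipschitz
maps $F:Z\to X\oplus X^0$ and $G:X\oplus X^0\to Z$ with $G\circ F=I_Z$. Let $A$
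and $B$ be as in (1). Since $I_X-BA$ is compact, the composition of
$A_\U:X^0\to Z^0$ and $B_\U:Z^0\to X^0$ is the identity of $X^0$. Thus
\[ (I_X\oplus A_\U)\circ F:Z\to X\oplus Z^0 \quad\mbox{and}\quad
   G\circ(I_X\oplus B_\U):X\oplus Z^0\to Z \]
are Lipschitz maps whose composition is $I_Z$. Apply proposition~\ref{P:linear}
with $Z$, $X$, $Z^0$ in place of $X$, $Y$, $E$. \hfill $\Box$

\bigskip
\noindent
Tsirelson's original space $T^*$ is reflexive, and it is isomorphic to its
hyperplanes and to its square. Its basis is strongly asymptotic $c_0$; this is
dual to the equivalence of the usual and the modified norms on $T$. For these
facts see \cite{CS}. We obtain

\begin{Cor} \label{C:tsirelson}
A Banach space $X$ is a coarse retract of $T^*$ if and only if it is isomorphic
to a complemented subspace of $T^*$. If $X$ is coarsely equivalent to $T^*$,
then each of the two spaces is isomorphic to a complemented subspace of the
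other. If moreover $X\simeq X\oplus X$, then $X\simeq T^*$.
\end{Cor}

\noindent
{\bf Proof} A space isomorphic to a complemented subspace is clearly a coarse
retract. The converse and the second assertion follow from
theorem~\ref{T:retract} and observation~\ref{O:fredholm}, since adding or
removing finitely many dimensions does not change $T^*$ up to isomorphism. In the
last case each of the two spaces is complemented in the other and isomorphic to
its square, so $X\simeq X\oplus T^*\simeq T^*$. \hfill $\Box$

\section{The space $Z(V)$} \label{S:space}

{\em In this section $V$ is any space with the properties listed in
theorem~\ref{T:fr}, and $\|\cdot\|_V$ is its norm.} For $x\in c_{00}$ define a
sequence $x^\sharp$ by
\[ x^\sharp(i)=\max_j\,2^{-|i-j|}|x(j)|\qquad(i\in\N). \]
It depends monotonically on $|x|$, and $|x|\leq x^\sharp$. We have
$(x+y)^\sharp\leq x^\sharp+y^\sharp$ in general, and
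$(x+y)^\sharp=x^\sharp\vee y^\sharp$ when $x$ and $y$ are disjoint. If
$\supp x\subseteq[p,q]$, then
\begin{equation} \label{E:decay}
x^\sharp(q+j)=2^{-j}x^\sharp(q)\quad(j\geq0),\qquad
x^\sharp(p-j)=2^{-j}x^\sharp(p)\quad(0\leq j<p).
\end{equation}
In particular $x^\sharp\in V$.

\begin{Def}
$Z(V)$ is the completion of $c_{00}$ under the norm $\|x\|=\|x^\sharp\|_V$.
\end{Def}

\noindent
The unit vectors form a 1-unconditional basis of $Z(V)$ with
$1\leq\|e_i\|\leq3$. For an infinite set $M\subseteq\N$, let $V_M$ be the
subspace $[e_i]_{i\in M}$ of $V$, with its basis enumerated in increasing order.
It again has the properties listed in theorem~\ref{T:fr}. Our main result is

\begin{Thm} \label{T:main}
Let $Z=Z(V)$.
\begin{itemize}
\item[(1)] $Z$ is reflexive. It contains neither $c_0$ nor any $\ell_p$,
 $1\leq p<\infty$, and it has no infinite dimensional superreflexive subspace.
\item[(2)] If a Banach space $X$ and $Z$ are coarse retracts of each other, then
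 $X$ is isomorphic to $Z$. In particular this holds if $X$ is uniformly
 homeomorphic or coarsely equivalent to $Z$.
\item[(3)] If $M,N\subseteq\N$ are infinite and $M\cap N$ is finite, then
 $Z(V_M)$ and $Z(V_N)$ are totally incomparable. Hence there is a continuum of
 pairwise totally incomparable spaces satisfying (1) and (2).
\end{itemize}
\end{Thm}

\noindent
Call a block sequence $(x_k)$ {\em well spaced} if
$\min\supp x_{k+1}-\max\supp x_k>2k+1$ for all $k$. Every block sequence has a
well spaced subsequence, and subsequences of well spaced sequences are well
spaced. The theorem will be deduced from two propositions about the linear
structure of $Z$.

\begin{Prop} \label{P:structure}
Let $Z=Z(V)$.
\begin{itemize}
\item[(a)] The basis of $Z$ is strongly asymptotic $c_0$, and $Z$ is isomorphic
 to its hyperplanes.
\item[(b)] Every well spaced block sequence $(x_k)$ in $Z$ is equivalent to a
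 block sequence in $V$. Consequently $(x_{2k-1})$ is not equivalent to
 $(x_{2k})$.
\item[(c)] $Z$ contains neither $c_0$ nor any $\ell_p$, and $Z$ is reflexive.
\end{itemize}
\end{Prop}

\begin{Prop} \label{P:codim}
Let $U$ and $U'$ be operators on $Z=Z(V)$ such that $I_Z-U'U$ is compact. Then
$U(Z)$ has finite codimension in $Z$.
\end{Prop}

\noindent
{\bf Proof of theorem~\ref{T:main}}\\
{\bf (1)} By proposition~\ref{P:structure}(c) only the last assertion needs
proof. Every infinite dimensional subspace of $Z$ contains an arbitrarily small
perturbation of a normalized block sequence. By proposition~\ref{P:structure}(a)
it therefore contains $\ell_\infty^n$'s uniformly, so it is not superreflexive.

\bigskip
\noindent
{\bf (2)} By proposition~\ref{P:structure}, theorem~\ref{T:retract} applies to
$Z$. Let $A,B,A',B'$ be the operators it provides, and consider the operators
$U=AA'$ and $U'=B'B$ on $Z$. The operator
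\[ I_Z-U'U=(I_Z-B'A')+B'(I_X-BA)A' \]
is compact, so $U(Z)$ has finite codimension by proposition~\ref{P:codim}. Since
$A(X)\supseteq U(Z)$, observation~\ref{O:fredholm} shows that $A$ is Fredholm.
Thus a finite codimensional subspace of $X$ is isomorphic to a finite
codimensional subspace of $Z$. As $Z$ is isomorphic to its hyperplanes, it is
isomorphic to all its finite codimensional subspaces and to all its finite
dimensional extensions. Hence $X\simeq Z$.

\bigskip
\noindent
{\bf (3)} Suppose that $S$ is an isomorphism from an infinite dimensional
subspace of $Z(V_M)$ into $Z(V_N)$. By reflexivity that subspace contains a
normalized weakly null sequence $(u_k)$. After passing to a subsequence, $(u_k)$
and $(Su_k)$ are equivalent to well spaced block sequences in $Z(V_M)$ and
$Z(V_N)$ respectively. By proposition~\ref{P:structure}(b) we obtain equivalent
block sequences in $V_M$ and in $V_N$. Once finitely many terms are deleted,
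these are disjointly supported in $V$. This contradicts tightness by support.
For the last assertion take a continuum of pairwise almost disjoint infinite
subsets of $\N$. \hfill $\Box$

\bigskip
\noindent
{\bf Proof of proposition~\ref{P:structure}}\\
{\bf (a)} Let $C$ be the constant of $V$ in definition~\ref{D:strong}, and let
$m$ correspond to $n$. Let $x_1,\ldots,x_n\in c_{00}$ be disjointly supported in
$(m,\infty)$, and put $h=(\sum_kx_k)^\sharp=\bigvee_kx_k^\sharp$. By
(\ref{E:sup}),
\[ \|(I-P_m)h\|_V\leq C\max_k\|x_k^\sharp\|_V=C\max_k\|x_k\|. \]
By (\ref{E:decay}), $h(i)=2^{i-m-1}h(m+1)$ for $i\leq m$, and so
\[ \|P_mh\|_V\leq h(m+1)\leq\max_k\|x_k\|. \]
Thus the basis of $Z$ is strongly asymptotic $c_0$ with constant $C+1$.

Let $\sigma$ be the right shift, $\sigma e_j=e_{j+1}$. The numbers $|i-j|$ and
$|i-j-1|$ differ by one, so
$\frac12x^\sharp\leq(\sigma x)^\sharp\leq2x^\sharp$ for all $x\in c_{00}$. Hence
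$\sigma$ is an isomorphism of $Z$ onto the hyperplane $[e_i]_{i\geq2}$. All
closed hyperplanes of a Banach space are mutually isomorphic.

\bigskip
\noindent
{\bf (b)} Let $\ran x_k=[p_k,q_k]$, and put $I_k=[p_k-k,q_k+k]\cap\N$. The
intervals $I_k$ are successive because $(x_k)$ is well spaced. So the vectors
$v_k=I_kx_k^\sharp$ form a block sequence in $V$. By (\ref{E:decay}),
\[ \|x_k^\sharp-v_k\|_V\leq2^{-k}\big(x_k^\sharp(p_k)+x_k^\sharp(q_k)\big)
   \leq2^{1-k}\|v_k\|_V. \]
For a finitely supported scalar sequence $(a_k)$ we have
\[ \sum_k|a_k|v_k\leq\Big(\sum_ka_kx_k\Big)^\sharp\leq\sum_k|a_k|x_k^\sharp. \]
Since $|a_k|\,\|v_k\|_V\leq\|\sum_ja_jv_j\|_V$ for each $k$, it follows that
\[ \Big\|\sum_ka_kv_k\Big\|_V\leq\Big\|\sum_ka_kx_k\Big\|
   \leq\Big(1+\sum_{k\geq1}2^{1-k}\Big)\Big\|\sum_ka_kv_k\Big\|_V
   =3\Big\|\sum_ka_kv_k\Big\|_V. \]
The sequences $(v_{2k-1})$ and $(v_{2k})$ are disjointly supported in $V$, so
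they are not equivalent. The same is then true of $(x_{2k-1})$ and $(x_{2k})$.

\bigskip
\noindent
{\bf (c)} If $Z$ contained $c_0$ or $\ell_p$, then some block sequence in $Z$
would be equivalent to the unit vector basis of that space. A well spaced
subsequence of it would contradict (b). By James's theorem, a space with an
unconditional basis which contains neither $c_0$ nor $\ell_1$ is reflexive.
\hfill $\Box$

\bigskip
\noindent
It remains to prove proposition~\ref{P:codim}. The argument is a version, with
gaps, of Casazza's criterion for a space not to be isomorphic to a proper
subspace (see \cite{G}). A space which is isomorphic to exactly those of its
subspaces that have finite codimension was first constructed by Gowers and
Maurey \c{}\cite{GM}, by other means.

\begin{Lem} \label{L:count}
Let $U$ be an operator on $Z=Z(V)$ such that the closure of $U(Z)$ has infinite
codimension. For all $m,r\in\N$ and $\varepsilon>0$ there are $n>m+r$ and
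$y\in c_{00}$ with
\[ \|y\|=1,\qquad\supp y\subseteq(m,n-r],\qquad\|P_nUy\|<\varepsilon. \]
\end{Lem}

\noindent
{\bf Proof} Put $s=m+r+1$, and choose linearly independent functionals
$\phi_1,\ldots,\phi_s\in Z^*$ which vanish on $U(Z)$. They remain independent on
$c_{00}$, so there are $w_1,\ldots,w_s\in c_{00}$ with
$\phi_i(w_j)=\delta_{ij}$. Let $n>m+r$ be so large that all the $w_j$ are
supported in $[1,n]$. The vectors
\[ P_nUe_i\quad(m<i\leq n-r)\qquad\mbox{and}\qquad w_1,\ldots,w_s \]
are $n+1$ vectors in an $n$-dimensional space, and the $w_j$ are independent.
Hence there is a norm one vector $y_n$, supported in $(m,n-r]$, with
$P_nUy_n=\sum_jb_{n,j}w_j$ for some scalars $b_{n,j}$. Since $\phi_j(Uy_n)=0$,
\[ |b_{n,j}|=|\phi_j(P_nUy_n)|=|(P_n^*\phi_j-\phi_j)(Uy_n)|
   \leq\|P_n^*\phi_j-\phi_j\|\,\|U\|. \]
The basis of the reflexive space $Z$ is shrinking, so the right side tends to
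$0$ as $n\to\infty$. Take $y=y_n$ for a large $n$. \hfill $\Box$

\bigskip
\noindent
{\bf Proof of proposition~\ref{P:codim}} The range of $U$ is closed by
observation~\ref{O:fredholm}. Suppose that it has infinite codimension. Since
$I_Z-U'U$ is compact and the basis is shrinking, we have
$\|(I_Z-U'U)(I_Z-P_m)\|\to0$. So there are $m_0$ and $c>0$ with
\begin{equation} \label{E:below}
\|Uy\|\geq c\|y\|\quad\mbox{for all } y\in[e_i]_{i>m_0}.
\end{equation}
We choose finitely supported vectors $y_1,z_1,y_2,z_2,\ldots$ inductively.
Suppose that $y_j$ and $z_j$ have been chosen for $j<k$. Let $m\geq m_0$ exceed
every element of their supports by more than $4k$. Apply lemma~\ref{L:count}
with this $m$, with $r=4k$ and with $\varepsilon=c\,2^{-k-2}$ to obtain $n$ and
$y_k$. Then put $z_k=(P_{n'}-P_n)Uy_k$, where $n'>n$ is so large that
\[ \|Uy_k-z_k\|<c\,2^{-k-1}. \]
By (\ref{E:below}), $z_k\neq0$. The choice of $m$ and $r$ makes
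$y_1,z_1,y_2,z_2,\ldots$ a well spaced block sequence. For a finitely supported
scalar sequence $(a_k)$,
\[ \Big\|U\sum_ka_ky_k-\sum_ka_kz_k\Big\|\leq\frac c2\max_k|a_k|
   \leq\frac c2\Big\|\sum_ka_ky_k\Big\|. \]
Together with (\ref{E:below}) this gives
\[ \frac c2\Big\|\sum_ka_ky_k\Big\|\leq\Big\|\sum_ka_kz_k\Big\|
   \leq\Big(\|U\|+\frac c2\Big)\Big\|\sum_ka_ky_k\Big\|. \]
So $(y_k)$ is equivalent to $(z_k)$, contrary to
proposition~\ref{P:structure}(b). \hfill $\Box$

\bigskip
\noindent
Proposition~\ref{P:codim} fails for $T^*$, which is isomorphic to its square. By
corollary~\ref{C:tsirelson}, the following question would have a positive answer
if $T^*$ had the Schroeder--Bernstein property, that is, if every complemented
subspace of $T^*$ containing a complemented copy of $T^*$ were isomorphic to
$T^*$.

\bigskip
\noindent
{\bf Question} Is $T^*$ determined by its uniform structure?

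\end{document}
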